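\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The KPZ fixed point at the rough-smooth boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
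Domino shuffling grows the two-periodic Aztec diamond one size at a time, and turns its rough-smooth boundary into a moving interface. For every fixed weight $a\in(0,1)$, we prove that this interface converges to the KPZ fixed point on macroscopic time intervals whose endpoints have ratio below an explicit constant. We also show that in the limit the last path evolves independently of the paths beneath it. The interface has overhangs and moves through a fluctuating medium, and the proof uses no formula involving two different times.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Give the dominoes of an Aztec diamond weights $1$ and $a\in(0,1)$ in a two-periodic pattern, and sample a tiling. The height function has a flat facet in the middle, the \emph{smooth} region, surrounded by a curved \emph{rough} region. Unlike the \emph{frozen} corners, this facet fluctuates at every site. Chhita, Dauvergne and Finn \cite{CDF26} proved that the steps along its edge converge to the Airy line ensemble. In particular there is a last path, and it converges to the Airy process.

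The Airy process is the fixed-time profile of growth in the Kardar--Parisi--Zhang (KPZ) class, and the model comes with a natural growth rule. Domino shuffling builds the diamond of size $k$ from the diamond of size $k-1$ by independent local moves. Under this rule the smooth region expands, and one can ask whether its edge is a KPZ interface in time as well as in space. The expected limit is the \emph{KPZ fixed point} \cite{MQR21}, the Markov process that defines the class.

At the frozen boundary of the uniform model this is known for an exact reason: the last path is a Markov chain in its own right, a discrete-time TASEP \cite{JPS98}. No such reduction is known at the rough-smooth boundary. There the last path has overhangs, exchanges islands with the smooth background, and interacts with the paths behind it. No formula for its law at two times is available. We show that the limit is the same nonetheless. Put
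\[
c=\frac a{1+a^2},\qquad T=\sqrt{1-2c}.
\]

\begin{introthm}[Informal version of Theorem \ref{T:main-1}]
Fix $a\in(0,1)$ and times $s,t$ with $1<t/s<2/(2-T)$. As the diamond is shuffled from size $sn$ to size $tn$, the last path at the midpoint of an arc of the rough-smooth boundary converges, under $1:2:3$ scaling, to the KPZ fixed point from a narrow wedge. The convergence is in finite-dimensional distributions in space and time.
\end{introthm}

This follows from a stronger statement about the mechanism.

\begin{introthm}[Informal version of Theorem \ref{T:main-2}]
On the same time intervals, the last path is asymptotically autonomous. Given the past and present of \emph{all} the Airy lines, the top line evolves by the transition kernel of the KPZ fixed point.
\end{introthm}

We know of no earlier proof of convergence to the KPZ fixed point for an interface with overhangs in a fluctuating two-dimensional medium. The restriction on $t/s$ is a limitation of the proof, and we have not been able to remove it; see Conjecture \ref{C:all}.

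\subsection{Previous work on the model}
The three phases of periodic dimer models were classified in \cite{KOS06}. Chhita and Johansson \cite{CJ16} found the extended Airy kernel at the rough-smooth boundary, and Beffara, Chhita and Johansson \cite{BCJ18,BCJ22} extracted the Airy point process from averaged heights. The closest work is \cite{CDF26}, whose fixed-time theorems we take as input. Domino shuffling comes from \cite{EKLP92,Pro03}. With periodic weights it was studied as a $(2+1)$-dimensional growth process by Chhita and Toninelli \cite{CT19,CT21}, who found its speed and proved that fluctuations in a smooth phase stay bounded. Those results concern translation-invariant states, and do not describe the edge of a facet.

\subsection{Related methods}
The KPZ fixed point was constructed from TASEP in \cite{MQR21}, and the directed landscape from Brownian last passage percolation in \cite{DOV22}. Convergence is known for the KPZ equation \cite{QS23,Vir20,Wu23} and for ASEP and the stochastic six-vertex model \cite{ACH24}, among other solvable models. Transferring it by comparing generators is an idea of Quastel and Sarkar \cite{QS23}.

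We borrow several other ideas. Our monotone comparison is the censoring inequality of Peres and Winkler \cite{PW13}, applied to a non-reversible chain. The multiscale replacement in Section \ref{S:KP} is a second-order Boltzmann--Gibbs principle in the sense of Gon\c calves and Jara \cite{GJ14}. The link between the KPZ fixed point and the Kadomtsev--Petviashvili (KP) equation is due to Quastel and Remenik \cite{QR22}. Section \ref{S:reflect} adapts Alexandrov's method of moving planes.

\subsection{Outline of the paper}
Section \ref{S:def} states the results and Section \ref{S:sketch} sketches the proof. Section \ref{S:tools} collects the tools, including a one-sided KP equation. Sections \ref{S:SHE}--\ref{S:conv} are probabilistic, and deduce the main theorems from these tools. The estimates on the correlation kernel are postponed to Section \ref{S:kernel}, and the one-sided KP equation is proved in Section \ref{S:KP}.

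\section{Definitions and main results}\label{S:def}

\subsection{The two-periodic Aztec diamond}
Let $\Lambda_k=\{(i,j)\in\Z^2:|i|+|j|\le k+1\}$. A site is \emph{new} at time $k$ if $i+j+k$ is odd, and \emph{old} otherwise. A \emph{height function of size $k$} is a map $h:\Lambda_k\to\frac14\Z$ which equals $(|j|-|i|)/4$ where $|i|+|j|\ge k$, and such that for a new site $u$ next to an old site $u'$,
\[
h(u)-h(u')\in
\begin{cases}
\{-\frac14,\frac34\}&\text{if $uu'$ is horizontal},\\
\{\frac14,-\frac34\}&\text{if $uu'$ is vertical}.
\end{cases}
\]
Erasing the edges along which $h$ changes by $\pm\frac34$ gives a domino tiling of the Aztec diamond.

Call the sites $(2X,2Y+1)$ \emph{base sites}, and let $N(h)$ count the erased edges that end at one. Let $\mu_k(h)$ be proportional to $a^{N(h)}$ for $k\equiv0,1$, and to $a^{-N(h)}$ for $k\equiv2,3\pmod4$. For $k\in4\N$ this is the two-periodic Aztec diamond. The height function of \cite{CDF26} is $-4h$ in rotated coordinates, and the base sites are their $a$-faces.

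\subsection{Domino shuffling}
To pass from $h_{k-1}$ to $h_k$, keep the heights at the sites that are old at time $k$. At each new site $u=(i,j)$ with $|i|+|j|<k$, toss an independent coin and set
\begin{equation}\label{E:rule}
h_k(u)=\begin{cases}
\min h_{k-1}(i,j\pm1)+\frac14&\text{with probability }p,\\
\max h_{k-1}(i\pm1,j)-\frac14&\text{with probability }1-p.
\end{cases}
\end{equation}
Here $p=\frac12$ for even $k$. For odd $k$, we take $p=1/(1+a^2)$ if $j+(k-1)/2$ is even, and $p=a^2/(1+a^2)$ otherwise. This is the shuffling algorithm, and $h_k$ has law $\mu_k$ \cite{Pro03}. The rule is monotone, and information travels at most one site per step.

\subsection{The limiting objects}
Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble, and put
\[
\cP^t_i(x)=t^{1/3}\mathcal A_i(t^{-2/3}x)-x^2/t,\qquad
\cN^t(x,y)=\#\{i:\cP^t_i(x)\ge y\}.
\]
These formulas specify a law for each $t$, and not a coupling of different times. The ensemble $\cP^t$ has the Brownian Gibbs property with variance $2$ \cite{CH14}. Let $\mathcal L$ be the directed landscape \cite{DOV22}. The \emph{KPZ fixed point} is the Markov process whose kernel $Q_t(f,\cdot)$ is the law of $x\mapsto\sup_z\,(f(z)+\mathcal L(z,0;x,t))$. From a narrow wedge it equals $\mathfrak h(t,x)=\mathcal L(0,0;x,t)$, and $\mathfrak h(t,\cdot)$ has the law of $\cP_1^t$.

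\subsection{Main results}
Set
\[
d=\Big(\frac{c(1+c)n}{8T}\Big)^{1/3},\qquad \ell=\frac{2T}{c}\,d^2,\qquad k(t)=4\lfloor tn/4\rfloor .
\]
At time $k\in4\N$, give the base site $(2X,2Y+1)$ the coordinates
\[
x=X/\ell,\qquad y=(Y+Tk/4)/d .
\]
The origin of these coordinates is the midpoint of the lower arc of the rough-smooth boundary, and the smooth region lies above it. A \emph{window} is the part of the lattice where $(x,y)$ lies in a fixed rectangle.

Let $H_k$ be the point of $\Z+\frac14$ nearest to the average of $h_k$ over the base sites in the central box of side $k^{3/4}$. This is the level of the facet. With $k=k(t)$, let $\cN_n(t,x,y)$ be the integer nearest to the average of $h_k-H_k$ over the base sites in a box of side $n^{1/30}$ around $(x,y)$. We call these variables \emph{counts}. They record the number of steps above a point, and $\cN_n(t,\cdot)$ converges to $\cN^t$ by \cite{CDF26}.

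Throughout the paper $a\in(0,1)$ is fixed, and $s,t>0$ satisfy
\begin{equation}\label{E:range}
1<t/s<2/(2-T).
\end{equation}

\begin{thm}\label{T:main-1}
For any finitely many points $(t_i,x_i,y_i)\in[s,t]\times\R^2$,
\[
\lim_{n\to\infty}\P\big(\cN_n(t_i,x_i,y_i)=0\text{ for all }i\big)
=\P\big(\mathfrak h(t_i,x_i)<y_i\text{ for all }i\big).
\]
\end{thm}

Let $\mathfrak h_n(t,x)$ be the $y$-coordinate at $x$ of the last Temperleyan backbone path of \cite{CDF26}. By \cite[Theorem 2.2]{CDF26}, the events $\{\mathfrak h_n(t,x)<y\}$ and $\{\cN_n(t,x,y)=0\}$ differ with probability $o(1)$. So Theorem \ref{T:main-1} says that $\mathfrak h_n\to\mathfrak h$ in finite-dimensional distributions on $[s,t]\times\R$.

A subsequential joint limit of the counts at several times is a coupling of Airy line ensembles. Theorem \ref{T:main-1} is immediate from the following.

\begin{thm}\label{T:main-2}
Let $s\le t_1<\dots<t_m\le t$, and let $(\cP^{t_1},\dots,\cP^{t_m})$ be any subsequential limit. Given $\cP^{t_1},\dots,\cP^{t_{m-1}}$, the top line $\cP_1^{t_m}$ has law $Q_{t_m-t_{m-1}}(\cP_1^{t_{m-1}},\cdot)$.
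\end{thm}

Since $s$ may be large, the duration $t-s$ is not bounded. Theorem \ref{T:main-2} also allows us to change the initial law, by conditioning $\cP^s$ on any event of positive probability. Condition \eqref{E:range} says that a signal leaving the middle row of the diamond at time $sn$ cannot reach a window by time $tn$. It should not be needed.

\begin{conj}\label{C:all}
Theorems \ref{T:main-1} and \ref{T:main-2} hold for all $0<s<t$.
\end{conj}

\section{Proof sketch and an auxiliary result}\label{S:sketch}

\subsubsection*{An inequality}
Call $A=\{f:f(x_i)<y_i\text{ for all }i\}$, with finitely many points $(x_i,y_i)$, a \emph{ceiling event}. We first show that the boundary is at least as correlated in time as the KPZ fixed point.

\begin{thm}\label{T:one-sided}
In the setting of Theorem \ref{T:main-2}, let $\chi$ be a bounded increasing function of finitely many counts at the times $t_1,\dots,t_{m-1}$. For every ceiling event $A$,
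\[
\E\big[\chi\,\mathbf 1(\cP_1^{t_m}\in A)\big]\le\E\big[\chi\,Q_{t_m-t_{m-1}}(\cP_1^{t_{m-1}},A)\big].
\]
\end{thm}

Weighting by $\chi$ gives the tiling an increasing density, and shuffling keeps it increasing. For such a law, resampling part of the tiling can only lower the heights. So to prove a lower bound we may resample as much as we like. We do it often enough to force local equilibrium, and rarely enough to leave linear statistics unchanged. The limit satisfies a one-sided KP equation. For test functions of the form $g(x)e^{\beta y}$, this becomes the Kolmogorov inequality for a stochastic heat equation with viscosity $1/(4\beta)$. We then let $\beta\to\infty$.

\subsubsection*{From the inequality to an equality}
Given the lower lines, the top Airy line is a Brownian motion held above a floor. This is an increasing conditioning, whatever the floor is. To use that, we translate the diamond downwards and lift its top line back into place, which is again an increasing conditioning. A reflection shows that the translate lies below the original. Hence the inequality of Theorem \ref{T:one-sided} holds \emph{conditionally on the lower lines}. It is an equality on average, so it is an equality for almost every floor, and this identifies the transition kernel.

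\subsubsection*{Local equilibrium}
The difficulty here is the smooth background, and we never try to separate it from the paths. Instead we condition on the outside of a mesoscopic block. We show that the conditional inverse Kasteleyn matrix is that of the smooth phase plus a small, slowly varying term (Proposition \ref{P:local}). The proof combines a crude bound on monomer correlations with the positivity of a covariance matrix.

\section{Basic tools}\label{S:tools}

For random variables, $\xi\prec b$ and $\xi=O_\prec(b)$ mean that $\|\xi\|_p\le C_{p,\eps}n^\eps b$ for all $p,\eps$. An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-\infty})$.

\subsection{Fixed-time estimates}
Let $\gamma$ be the height function of the full-plane smooth phase, with mean zero on base sites. We use the following known facts, for $k\in4\N$ of order $n$. One more is stated in \eqref{E:CJ}.
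\begin{enumerate}[label=(F\arabic*)]
\item The variables $H_k$ are tight. The counts $\cN_n(t,\cdot)$ converge to $\cN^t$ in finite-dimensional distributions, also along convergent sequences of points. Near distinct points, $h_k-H_k-\cN_n$ converges to independent copies of $\gamma$, independent of $\cN^t$. See \cite[Theorem 6.8]{CDF26} and \cite{BN25}.
\item On a subset $S$ of a window, the tiling is within $Cn^{-1/3}|S|^4$ of the smooth phase in total variation. On the central box of side $n^{4/5}$ it is within $O(n^{-\infty})$. See \cite[Proposition 4.5]{BCJ22} and \cite[Lemmas 5.5, 5.6]{CDF26}.
\item The field $\gamma$ has Gaussian tails and exponentially decaying covariances, and the smooth phase has a trivial tail $\sigma$-field \cite[Lemmas 5.10, 6.5]{CDF26}.
\end{enumerate}
For a function $f(x,y)$ and a field $g$ on the base sites, write
\[
\ip fg=\frac1{\ell d}\sum_u f(x_u,y_u)g(u),\qquad Z_k(f)=\ip f{h_k},\qquad Z^t(f)=\iint f\,\cN^t\,dx\,dy .
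\]
Note that $Z^t(V_y)=\sum_i\int V(x,\cP^t_i(x))\,dx$.

\begin{lem}\label{L:basic}
\begin{enumerate}[label=(\alph*)]
\item In a window, $h_k(u)$ has uniformly bounded moments. If $f\in C_c^\infty$ has integral zero, then $Z_{k(t)}(f)\to Z^t(f)$ in law and with all moments, jointly with the counts. The same holds for sums along one column.
\item Four steps of shuffling preserve the law of $\gamma$, and $\P(H_{k+4}\ne H_k)=O(k^{-3/2})$.
\item On a fixed box around a point of a window, $h_k-H_k-\cN_n$ is asymptotically a copy of $\gamma$, independent of $H_k$, of $\cN_n$, and of the heights at distance more than $n^{1/30}$. The same holds for $h_k-H_k$ at the centre.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $h(u)=b-1$ and $h'(u)=b+1$, replace $(h,h')$ by $(h'-1,h+1)$ on the component of $u$ in $\{h'\ge h+2\}$. This cluster swap \cite{She05} is a weight-preserving injection, so the law of $h_k(u)$ is log-concave. These laws are tight by (F1), and so have uniform exponential tails. Now approximate $Z_k(f)$ in $L^2$ by sampling finitely many uniform points, and use (F1).

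(b) By (F2), four steps preserve the smooth phase. By ergodicity they send $\gamma$ to $\gamma'+v$, where $\gamma'$ is a copy of $\gamma$ and $v$ is a constant. The averages of $\gamma$ and $\gamma'$ over the central box have variance $O(k^{-3/2})$. So $H_{k+4}=H_k+v$ outside probability $O(k^{-3/2})$, and tightness forces $v=0$.

(c) By (F2) the tiling couples to the smooth phase on the box of radius $n^{1/30}$. The level $H_k+\cN_n$ can be read from the outer half of this box with probability $1-o(1)$. The claim follows from the Gibbs property and tail triviality.
\end{proof}

By (b), with probability $1-o(1)$ the level of the facet is the same at all times that we consider. We call it $H$.

\subsection{Censoring}
Height functions form a distributive lattice, and $\log\mu_k(h)$ is affine in $h$. So the conditional laws of $\mu_k$, given the heights on any set, satisfy the FKG inequality and increase with those heights. Say that $\rho$ is \emph{increasing on $U$} if $\rho(h)\le\rho(h')$ whenever $h\le h'$ and $h=h'$ off $U$.

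\begin{lem}\label{L:censor}
Let $\rho$ be increasing on $U$, and let $\Psi$ be decreasing.
\begin{enumerate}[label=(\alph*)]
\item Let $R$ be conditional expectation given the heights outside a subset of $U$. Then $R\rho$ is increasing on $U$, and $\E[\rho\Psi]\le\E[(R\rho)\Psi]$.
\item $\E[\rho(h_{k-1})\mid h_k]$ is increasing on the set of sites whose neighbours all lie in $U$, and $\E[\Psi(h_k)\mid h_{k-1}]$ is decreasing.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is monotonicity and FKG for the conditional laws. Given $h_k$, we recover $h_{k-1}$ by sampling each overwritten height independently from its $\mu_{k-1}$-law given its four neighbours. This reversed step is monotone, as is \eqref{E:rule}.
\end{proof}

\subsection{A one-sided KP equation}
Call a sequence of functions $\rho^n(h_{k(s)})\in[0,1]$ \emph{admissible} if each is increasing on $U=\{j<-n^{4/5}\}$. Below, $\chi$ denotes a bounded function of finitely many counts.

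\begin{prop}\label{P:KP}
Let $\rho^n$ be admissible. Along a subsequence there are $[0,1]$-valued functions $\rho_r$ of $\cP^r$, for $r\in[s,t]$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\E[\rho^n\chi(\cN_n(s,\cdot))]\to\E[\rho_s\chi(\cN^s)]$.
\item If $\rho^n$ is supported on $\{H=b\}$ for some $b$, and $\chi$ is decreasing, then
\[
\limsup\E[\rho^n\chi(\cN_n(t,\cdot))]\le\E[\rho_t\chi(\cN^t)].
\]
If instead $\rho^n$ does not depend on the heights in $U$, the left side converges to the right side for every $\chi$.
\item Let $V\in C_c^\infty(\R^2)$ be nonnegative, and let $F$ be increasing with three bounded derivatives. Put $Z=Z^r(V_y)$. Then, in integrated form on every subinterval of $[s,t]$,
\begin{equation}\label{E:KP}
\frac{d}{dr}\E[\rho_rF(Z)]\ge
\E\Big[\rho_r\Big(F'(Z)\,Z^r\big(\tfrac14V_{xx}+\tfrac1{12}V_{yyyy}\big)+\tfrac12F''(Z)\,Z^r\big((VV_y)_y\big)\Big)\Big].
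\end{equation}
\end{enumerate}
\end{prop}

The proof is in Section \ref{S:KP}.

\section{Comparison with the stochastic heat equation}\label{S:SHE}

For $\beta>0$ let
\[
\cZ_r(x)=\sum_ie^{\beta\cP^r_i(x)},\qquad \cD=\frac1{4\beta}\partial_x^2+\frac{\beta^3}{12}.
\]
All moments of $\cZ_r(x)$ are finite, and they have Gaussian decay in $x$ by stationarity of $\mathcal A$. In this section $(f,g)=\int fg\,dx$.

\begin{proof}[Proof of Theorem \ref{T:one-sided}]
Rename $t_{m-1},t_m$ as $s,t$. The claim is an equality for constant $\chi$, so assume $0\le\chi\le1$. Fix $b$, and let $\chi^b$ be $\chi$ computed with $b$ in place of $H$. The reversed chain is monotone, so $\rho^n=\mathbf 1(H_{k(s)}=b)\,\E[\chi^b\mid h_{k(s)}]$ is admissible. By Proposition \ref{P:KP}(i), (ii) and a sum over $b$, it suffices to show
\begin{equation}\label{E:goal}
\E[\rho_t\mathbf 1(\cP^t_1\in A)]\le\E[\rho_sQ_{t-s}(\cP^s_1,A)].
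\end{equation}

Let $u(r,g)=\E[\rho_re^{-(g,\cZ_r)}]$. Apply \eqref{E:KP} with $F(z)=-e^{-z}$ for $z\ge0$, and with $V=g(x)e^{\beta y}$, where $g\in C_c^\infty$ is nonnegative. This $V$ is allowed after cutting off in $y$ and using dominated convergence. Since $\sum_ie^{2\beta\cP_i^r}\le\cZ_r^2$, we get
\begin{equation}\label{E:sub}
\partial_ru(r,g)\le\E\Big[\rho_re^{-(g,\cZ_r)}\Big(-(\cD g,\cZ_r)+\frac\beta2(g^2,\cZ_r^2)\Big)\Big].
\end{equation}
This extends to smooth $g\ge0$ which, with two derivatives, grow at most exponentially. The right side is the generator of the stochastic heat equation
\begin{equation}\label{E:SHE}
\partial_vg_v=\cD g_v+\sqrt\beta\,g_v\dot W
\end{equation}
applied to $u(r,\cdot)$, where $\dot W$ is space-time white noise.

Let $g_v$ solve \eqref{E:SHE} from $g_0=g$, independently of everything else. Let $p_\eps$ be an even mollifier, and set $f(r,v)=\E\,u(r,g_v*p_\eps)$. By \eqref{E:sub} and It\^o's formula, in the sense of distributions,
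\[
(\partial_r-\partial_v)f\le\frac\beta2\,\E\Big|\big((g_v*p_\eps)^2,\cZ_r^2\big)-\big(g_v^2,(\cZ_r*p_\eps)^2\big)\Big| .
\]
The right side tends to zero uniformly as $\eps\to0$. The function $f$ is Lipschitz in $v$, and $f-Cr$ is nonincreasing in $r$. So we may integrate along the line $r+v=t$, up to its endpoints. This gives $u(t,g)\le\E\,u(s,g_{t-s})$.

The fundamental solution of \eqref{E:SHE} is symmetric in law. Let $\cZ^*$ be the solution at time $t-s$ from the initial data $e^{\beta\cP_1^s}\le\cZ_s$. Then
\[
\E[\rho_te^{-(g,\cZ_t)}]\le\E[\rho_se^{-(g,\cZ^*)}].
\]
Let $g$ tend to $\sum_ie^{-\beta y_i}\delta_{x_i}$, where $(x_i,y_i)$ are the points defining $A$, and then let $\beta\to\infty$. The left side tends to the left side of \eqref{E:goal}.

The function $\beta^{-1}\log\cZ^*$ is the solution of the standard KPZ equation in $1:2:3$ scaling, with time unit $2\beta^3$ and space unit $2\beta^2$. For continuous initial data $f\le C(1+|x|)$, this solution converges in law, locally uniformly, to $Q_{t-s}(f,\cdot)$; see \cite[Theorem 1.8]{Wu23} and \cite{QS23,Vir20}. The limit has no atoms at fixed points, and \eqref{E:goal} follows.
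\end{proof}

\section{Reflection}\label{S:reflect}

In this section and the next we work along a subsequence on which all counts converge jointly with $H$.

\subsection{Opposite arcs are independent}
The model is symmetric under $j\mapsto-j$. Let $\cN_n'$ denote the counts of the mirror image, which describe the upper arc.

\begin{lem}\label{L:indep}
The conditional law of finitely many of the variables $\cN'_n(s,\cdot)$ and $\cN_n'(t,\cdot)$, given $h_{k(s)}$ on $\{j\le0\}$, converges in probability to their unconditional limit law.
\end{lem}

\begin{proof}
Let $\Gamma$ denote the heights on the row $j=0$. By (F2), they determine $H$ with probability $1-o(1)$. Given $\Gamma$, the two halves of the diamond are independent and have mirror-image laws. So if $\chi$ depends only on the lower half and on coins there, and $\chi'$ is its mirror image, then
\begin{equation}\label{E:RP}
\Var(\E[\chi\mid\Gamma])=\Cov(\chi,\chi').
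\end{equation}

\emph{Step 1: the central column.} Each increment of $h$ along the column $i=0$ takes one of two values. By Kasteleyn's theorem, the partition function of the left half is a maximal minor of a fixed real matrix, indexed by the places where the larger value is taken. The right half contributes the same factor. By the Cauchy--Binet formula these places form a determinantal process with a symmetric kernel. So distinct increments are negatively correlated, and their sum is deterministic.

For $f\in C_c^\infty(\R)$ with $0\le f\le1$, let $\chi_f=\sum_jf(y_j)(h(0,j)-h(0,j+1))$. Let $f_M$ be such a function which equals $1$ on $[-M,M]$. For large $M$, the two facts above give
\[
|\Cov(\chi_f,\chi_f')|\le\Cov(\chi_f,\chi_{f_M}).
\]
By Lemma \ref{L:basic}(a), the right side tends to $\iint f(y)(1-f_M(y'))K_{\rm Ai}(y,y')^2\,dy\,dy'$, where $K_{\rm Ai}$ is the rescaled Airy kernel. Here we used that $K_{\rm Ai}$ is a projection. This limit vanishes as $M\to\infty$. By \eqref{E:RP}, at any time, $\chi_f$ is asymptotically uncorrelated with every bounded function of the closed upper half.

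\emph{Step 2: monotonicity.} Condition on a large central box at time $k(s)$, and use Lemma \ref{L:basic}(c). We find that in the limit, given $H$, the counts of both arcs at both times are associated. Raising the central box by $m$ and then subtracting $m$ everywhere amounts to lowering the boundary values. So the joint law of these counts given $H=b$ is stochastically decreasing in $b$.

\emph{Step 3: one time.} Let $\chi$ be a bounded increasing function of the upper counts at time $s$, and let $\varpi$ be either of
\[
\mathbf 1(H=b)\big(\chi-\E[\chi\mid H=b]\big),\qquad \mathbf 1(H\le b)-\P(H\le b).
\]
An affine function of $\varpi$ is admissible, and does not depend on the heights in $U$. Let $u(r,x)=\Cov(\rho_r,\cZ_r(x))$. By Step 2, $u(s,\cdot)\ge0$.

The mean $\E\cZ_r$ solves $\partial_r=\cD$, by \eqref{E:Airy-KP} below. So \eqref{E:KP} with $F(z)=z$ gives $\partial_ru\ge\cD u$, and hence $u(t,\cdot)\ge e^{(t-s)\cD}u(s,\cdot)$. By \eqref{E:range} and the conservation of $H$, the variable $\E[\varpi\mid h_{k(t)}]$ is asymptotically a function of the closed upper half. Step 1 gives $u(t,0)=0$. As the heat kernel is positive, $u(s,\cdot)=0$.

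For the first choice of $\varpi$, this says that the upper and lower counts at time $s$ are uncorrelated given $H$. Uncorrelated families of associated variables are independent \cite{New84}. For the second choice, it says that the mean counts do not depend on $H$. The same argument applies at time $t$. Stochastically ordered laws with equal means are equal, so the two-time law of the counts does not depend on $H$. By \eqref{E:RP}, at each of the two times the lower counts are asymptotically independent of the closed upper half.

\emph{Step 4: two times.} Given $h_{k(t)}$, the law of the upper counts at time $s$ depends asymptotically only on the closed upper half. So by Step 3 and symmetry, every upper count is uncorrelated with every lower count given $H$, whatever their times. By association the two families are independent given $H$, and hence independent. Apply \eqref{E:RP} once more.
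\end{proof}

\subsection{Moving the mirror}
Fix a ceiling event $A$. For a finite set $S\subset\R^2$ and $\kappa\ge0$, let
\[
\Phi^\kappa_S(v)=\P\big(\cP^t_1-\kappa\in A\ \big|\ \text{the counts of $\cP^s-\kappa$ on $S$ equal $v$}\big).
\]

\begin{lem}\label{L:compare}
If $v\ge v'$, then $\Phi^0_S(v)\le\Phi_S^\kappa(v')$ whenever both sides are defined.
\end{lem}

\begin{proof}
Let $h'$ be the reflection of $h=h_{k(s)}$ in the row $j=-\lfloor\kappa d\rfloor$, and let $\Gamma_\kappa$ denote their common heights on this row. Then $h'$ is a two-periodic Aztec diamond translated downwards by $\lfloor\kappa d\rfloor$ periods. Its counts in our windows converge to those of $\cP^s-\kappa$, and they are upper counts of $h$.

A height function of size $k$ is at most $(k-2|i|)/4$ at old sites and at most $(k+1-2|i|)/4$ at new sites, with equality on the boundary. This bound is invariant under vertical translation. So $h'\le h$ on the part of the boundary of $\Lambda_k$ below the mirror, and this stays true when both are shuffled.

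Put a fixed box around each point of $S$. Given $\Gamma_\kappa$, and given ordered data for $h$ and $h'$ on these boxes, we can couple them so that $h'\le h$ below the mirror. Shuffle both with the same coins. The order persists below a row which descends one site per step, so by \eqref{E:range} it holds in the window at time $k(t)$. Since $\Gamma_\kappa$ determines $H$, the conditional probability of $A$ for $h$ is at most that for $h'$, up to $o(1)$.

By Lemma \ref{L:basic}(c), given $\Gamma_\kappa$ and the counts, the data on the boxes are asymptotically $H+v$, respectively $H+v'$, plus independent copies of $\gamma$. Use the same copies for both, and average over them. Large boxes determine the counts with probability close to $1$. Hence
\[
\P(A,\ \text{counts}=v)\le
\E\big[\mathbf 1(\text{counts}=v)\,\P(A\text{ for }h'\mid\Gamma_\kappa,\ \text{counts of }h'=v')\big]+o(1).
\]
By Lemma \ref{L:indep}, the inner probability tends to $\Phi^\kappa_S(v')$ in probability.
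\end{proof}

\section{Convergence to the KPZ fixed point}\label{S:conv}

Write $\cP=\cP^s$. We first check that pulling up the top line leaves the other lines behind.

\begin{lem}\label{L:lift}
Let $D=\{x_0<\dots<x_m\}$ and $y_0,y_m\in\R$. Condition on
\[
E_\kappa=\{\cP_1(x_0)\ge\kappa+y_0,\ \cP_1(x_m)\ge\kappa+y_m\}.
\]
As $\kappa\to\infty$, the vector $(\cP_1-\kappa)|_D$ converges in law to a Brownian bridge of variance $2$ from $y_0$ to $y_m$, and $(\cP_2-\kappa)|_D\to-\infty$ in probability.
\end{lem}

\begin{proof}
By scaling take $s=1$. Let $p$ be the heat kernel of variance $2$, and $a_x(y)=e^{-xy-2x^3/3}\mathrm{Ai}(y+x^2)$. The points of $\cP$ over $D$ are determinantal, with kernel
\[
-\mathbf 1(x<x')p_{x'-x}(y,y')+J(x,y;x',y'),\qquad J=\int_0^\infty a_x(y+\lambda)a_{-x'}(y'+\lambda)\,d\lambda .
\]
Fix $M$ and consider points above $\kappa-M$. By the Airy asymptotics, each factor $J$ has size $\exp(-\frac43\kappa^{3/2}+O(\kappa))$, also after integration.

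In the correlation function with one point over each $x_i$, exactly one term has a single factor $J$, namely
\[
J(x_m,z_m;x_0,z_0)\prod_ip_{x_{i+1}-x_i}(z_i,z_{i+1}).
\]
If some $x_i$ carries two points, every term has at least two such factors. So, given $E_\kappa$, the second line stays below $\kappa-M$ on $D$ with probability $1-o(1)$. On the event that the top line stays above $\kappa-M$, its law is asymptotically proportional to the displayed term. The factor $J$ decays at a rate of order $\sqrt\kappa$ in $z_0$ and $z_m$, which pins the endpoints. Finally, the top line dominates a Brownian bridge by the Gibbs property. So it stays above $\kappa-M$ with probability close to $1$ when $M$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main-2}]
First let there be two times, $s$ and $t$. Put $\Phi=\P(\cP_1^t\in A\mid\cP)$ and $Q(f)=Q_{t-s}(f,A)$. Both the shuffle and the narrow wedge solution have Airy marginals, so
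\begin{equation}\label{E:mean}
\E\Phi=\E Q(\cP_1).
\end{equation}
We must show that $\Phi=Q(\cP_1)$.

\emph{Step 1: removing the lower lines.} Fix $D$ as in Lemma \ref{L:lift}, and let $S=D\times(2^{-i}\Z\cap[-i,i])$. For a function $f$, let $[f]$ be $f|_D$ rounded down to this grid, with value $-\infty$ below the grid and off $D$. Then $Q([f])\ge Q(f)$. Let $v[f]$ be the counts on $S$ of the single line $f$.

Let $\Phi_S^\infty(f)$ be a subsequential limit of $\Phi^\kappa_S(v[f])$ as $\kappa\to\infty$; there are finitely many vectors $v[f]$. The counts of $\cP$ are at least $v[\cP_1]$. So Lemma \ref{L:compare} gives
\begin{equation}\label{E:upper}
\E[\Phi\mid\text{counts on }S]\le\Phi_S^\infty(\cP_1).
\end{equation}

Let $y_0,y_m$ lie in the grid, and let $\psi\ge0$ be bounded and increasing. Apply Theorem \ref{T:one-sided} to $\chi=\mathbf 1_{E_\kappa}\psi([\cP_1-\kappa])$ and to the translate of $A$ by $\kappa$. Divide by $\P(E_\kappa)$ and let $\kappa\to\infty$. By Lemma \ref{L:lift}, for the bridge $B$ from $y_0$ to $y_m$,
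\begin{equation}\label{E:bridge}
\E\big[\psi([B])\Phi_S^\infty(B)\big]\le\E\big[\psi([B])Q([B])\big].
\end{equation}

\emph{Step 2: autonomy.} Condition on the lower lines and on $\cP_1(x_0),\cP_1(x_m)$. Then $\cP_1|_D$ is a Brownian bridge reweighted by the probability $\psi$ that its interpolation stays above $\cP_2$. This $\psi$ is continuous and increasing. As $i\to\infty$, rounding the endpoints and the argument of $\psi$ changes the law of $[\cP_1]$ by $o(1)$ in total variation. So for every $[0,1]$-valued function $\varpi$ of the lower lines, \eqref{E:bridge} gives
\begin{equation}\label{E:floor}
\E[\varpi\,\Phi^\infty_S(\cP_1)]\le\E[\varpi\,Q([\cP_1])]+o(1).
\end{equation}

Let $i\to\infty$, and then let $D$ increase to a dense set. The left side of \eqref{E:upper} tends to $\Phi$ in $L^1$, and $Q([\cP_1])\to Q(\cP_1)$. By \eqref{E:mean}, and \eqref{E:floor} with $\varpi=1$, the difference of the two sides of \eqref{E:upper} tends to zero in $L^1$. Hence $\Phi$ is a function of $\cP_1$.

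Put $\Delta=\Phi-Q(\cP_1)$. We also get $\E[\varpi\Delta]\le0$ for every $\varpi$, and so by \eqref{E:mean},
\[
\E[\Delta\mid\cP_2,\cP_3,\dots]=0 .
\]

\emph{Step 3: floors determine the kernel.} Let $\phi\in C_c^\infty(\R)$ be nonnegative. Use the Gibbs property for $\cP_2$ on an interval containing the support of $\phi$, and translate $\cP_2$ by $\phi$. This does not affect $\Delta$. By the Cameron--Martin formula,
\[
\E[\Delta\,\varpi\,\mathbf 1(\cP_1-\cP_2>\phi)]=\E[\Delta\,\tilde\varpi]=0,
\]
where $\tilde\varpi$ is an integrable function of the lower lines. By monotone limits this holds for all continuous, compactly supported $\phi\ge0$. The events $\{\cP_1-\cP_2>\phi\}$ then form a $\pi$-system which, together with the lower lines, generates the $\sigma$-field of $\cP$. So $\Delta=0$.

\emph{Step 4: several times.} For a bounded function $\chi$ of counts at the times $t_1,\dots,t_{m-1}$, let $\delta(\chi)$ be the right side minus the left side in Theorem \ref{T:one-sided}. If $\chi$ depends on a single time, the two-time case and the semigroup property give $\delta(\chi)=0$.

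Now let $\chi$ depend on finitely many truncated counts, and let $\Sigma$ be their sum. Then $\delta(\Sigma)=0$. For large $C$, both $C\Sigma+\chi$ and $C\Sigma-\chi$ are increasing. Theorem \ref{T:one-sided} gives $\pm\delta(\chi)\ge0$, so $\delta(\chi)=0$.
\end{proof}

\section{Correlation kernel and estimates}\label{S:kernel}

Throughout this section $k\in4\N$ is of order $n$, and all sites lie in a window.

\subsection{The critical gauge}
The vertices of the dimer graph are the unit squares. The \emph{cell} $(X,Y)$ consists of the four squares around the site $(2X+1,2Y)$. If $z_1,z_2$ are the shifts in $X$ and $Y$, a real Kasteleyn matrix is
\[
K=\begin{pmatrix}1-az_1&1-az_2^{-1}\\1-az_2&-(1-az_1^{-1})\end{pmatrix},\qquad
-\det K=a\Big(\frac2c-z_1-z_1^{-1}-z_2-z_2^{-1}\Big).
\]
Let $G$ be its exponentially decaying inverse, which describes the smooth phase. Let $K_k^{-1}$ be the inverse on the Aztec diamond.

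Define $m>0$ by $\cosh m=1/c-1$, so that $\sinh m=T/c$. From now on we conjugate all matrices so as to replace $z_1$ by $e^{\pm m}z_1$. For the appropriate sign, \cite[Theorem 2.7]{CJ16} (also \cite[Theorem 10.6]{CDF26}) gives
\begin{equation}\label{E:CJ}
|K_k^{-1}-G|\le Cn^{-1/3}\quad\text{for all pairs of vertices in a window.}
\end{equation}
The conjugation factor $|G(\mathrm i)|$ in those papers equals $e^{-m/2}$. The sign depends only on the colouring, and we write the argument for $+$.

If $K\psi=0$, then each of the two components of $\psi$ is harmonic for the walk on cells with probabilities $\frac c2e^{\pm m}$ for horizontal steps and $\frac c2$ for vertical steps. Left null vectors are harmonic for the reversed walk. The entries of $G$ are finite combinations of the Green function of this walk. So their sums in absolute value along a column are bounded, they are $O(\exp(-c'\Delta Y^2/(|\Delta X|+|\Delta Y|)))$, and the product of two entries with opposite displacements decays exponentially.

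For small $\zeta$, define $E(\zeta)$ by $\cosh(m+E)+\cosh\zeta=1/c$. It is even, and
\[
E(\zeta)=E_2\zeta^2+O(\zeta^4),\qquad E_2=-d^2/\ell .
\]
Let $e_\zeta$ be the null vector of $K$ with first component $e^{\zeta Y+E(\zeta)X}$. Let $e'_\zeta$ be the left null vector with first component $e^{-\zeta Y-E(\zeta)X}$. The \emph{$r$-block} around a cell is the rectangle $|\Delta X|\le r$, $|\Delta Y|\le\sqrt r$.

\begin{lem}\label{L:reg}
Let $B$ be bounded by $M$ on a product of two $r$-blocks, with $KB=BK=0$ there. Let $L$ be large, with $L^6\le r$. On the concentric $r/L^6$-blocks, with coordinates measured from the centres,
\begin{equation}\label{E:rep}
B=\iint e_{\mathrm i\theta}\otimes e'_{\mathrm i\theta'}\,d\mathfrak m(\theta,\theta')+O(Mr^2e^{-c'L^2}),
\end{equation}
where $\mathfrak m$ is supported on $|\theta|,|\theta'|\le L^2/\sqrt r$ and has total variation at most $CL^4M$. With a further error $ML^4(C/L)^N$, each component of $B$ is a polynomial of degree $N$ there.
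\end{lem}

\begin{proof}
Consider the first component, in one variable. Let $r'=r/L^2$. From $|X|\le r'/2$, $|Y|\le\sqrt r/2$, the walk reaches the column $r'$ inside the block, except with probability $Ce^{-c'L^2}$. The hitting distribution has characteristic function $e^{-(r'-X)E(\mathrm i\theta)}$, and $E(\mathrm i\theta)\ge c'\theta^2$ on $[-\pi,\pi]$. Fourier inversion, truncated to $|\theta|\le L^2/\sqrt r$, gives the representation.

The first row of $K$ expresses the second component through the first, by a geometric series along the column. So the representation holds for both components. Repeat in the other variable. On the small blocks the exponents are $O(1/L)$, and Taylor expansion gives the last claim.
\end{proof}

\subsection{A local law}
Let $\cG$ be the $\sigma$-field of the heights outside a rectangle. Given $\cG$, the tiling inside is a dimer model. Write its inverse Kasteleyn matrix as $G+B_\cG$. Then $KB_\cG=B_\cG K=0$ away from the sides of the rectangle.

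\begin{lem}\label{L:apriori}
With overwhelming probability, $|B_\cG|\le\exp(\log^Cn)$.
\end{lem}

\begin{proof}
Let $K+A$ be obtained from $K$ by multiplying each edge $e$ that crosses the sides of the rectangle by a variable $t_e$, and adding a variable $t_0$ to one entry $(\mathsf b,\mathsf w)$ inside. Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients of a polynomial in these variables. Once the crossing dimers are fixed, the determinant factorizes into an inner and an outer part. Therefore
\[
\E|(G+B_\cG)(\mathsf w,\mathsf b)|\le\|\det(1+AK_k^{-1})\| .
\]

\emph{Step 1: the smooth phase.} Let $G_A=G(1+AG)^{-1}$. We claim that for every $j\times j$ minor of $G_A$, including $j=0$,
\begin{equation}\label{E:monomer}
\|\det(1+AG)\cdot\text{minor}\|\le C^{j+1}.
\end{equation}
Work on an $N\times N$ torus, with $m'<m$ in place of $m$. By Jacobi's identity, the left side is at most the weight of matchings with $2j$ or $2j+2$ prescribed monomers, divided by $|\det K|$.

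Expand this weight using transfer matrices from column to column. By reflection symmetry these alternate between a nonnegative matrix $\mathsf T$ and its transpose; the field $m'$ only contributes a function of the conserved flux. A monomer acts as one more incoming horizontal dimer. So it inserts an operator of bounded norm. If the monomers span $q$ cells horizontally, their weight is therefore at most
\[
C^{j+1}\|\mathsf T\|^{2q}\,\mathsf Z_{N-q}\le C^{j+1}\,\mathsf Z_N^{q/N}\,\mathsf Z_{N-q},\qquad \mathsf Z_{N'}=\operatorname{Tr}(\mathsf T\mathsf T^\top)^{N'}.
\]

The symbol of $\det K$ has no zeros on the unit torus, so Riemann sums for its logarithm converge exponentially fast. Hence each of Kasteleyn's four determinants on the $N'\times N$ torus has modulus $e^{NN'f+o(1)}$, for one constant $f$. Thus $\mathsf Z_{N'}\le2e^{NN'f+o(1)}$. Let $N\to\infty$ and then $m'\uparrow m$ to get \eqref{E:monomer}.

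\emph{Step 2: expansion.} Let $B$ be $K_k^{-1}-G$ restricted to a window containing the rectangle, and let $M=KBK$. Then $B=GMG$. Apply \eqref{E:CJ} on a larger window, and Lemma \ref{L:reg} with $L=N=\lceil\log n\rceil$. It follows that $M$ is within $O(n^{-\infty})$ of a matrix of rank $\log^Cn$. Now
\[
\det(1+AK_k^{-1})=\det(1+AG)\det\big(1+M(G-G_A)\big).
\]
Expand the last determinant into products of minors of $M$, $G$ and $G_A$. There are at most $n^{Cj}$ terms of order $j$. The minors of $G$ obey \eqref{E:monomer} with $A=0$. A $j\times j$ minor of $M$ is at most the product of its $j$ largest singular values $\sigma_i$. So the norm is at most $C\prod_i(1+n^C\sigma_i)\le\exp(\log^Cn)$. Markov's inequality and a union bound finish the proof.
\end{proof}

\begin{prop}\label{P:local}
Let $n^{1/100}\le r\le n^{2/3}$, let $\eps>0$ be small, and suppose that the rectangle contains the $r$-block around $u$. With overwhelming probability, $B_\cG$ has the form \eqref{E:rep} on the $rn^{-\eps}$-block around $u$, with error $O(n^{-\infty})$ and with
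\[
|\theta|,|\theta'|,\ \|\mathfrak m\|\le n^\eps r^{-1/2}.
\]
The same holds in the smooth phase. It also holds for $K_k^{-1}-G$, with $r=\ell$.
\end{prop}

\begin{proof}
The last claim is \eqref{E:CJ} and Lemma \ref{L:reg}. For the others it suffices to bound $B_\cG$ by $n^{\eps}r^{-1/2}$ on a slightly smaller block. By the geometric series in the proof of Lemma \ref{L:reg}, we need only bound its $(1,1)$ component.

Suppose we have a bound $M\le\exp(\log^Cn)$. Take $L=n^{\eps'}$, and $N$ a large multiple of $\log(Mn)/\log L$. On the block $S$ of size $r_1=r/L^6$, the $(1,1)$ component is within $(Mn)^{-10}$ of a real polynomial $\beta(p,q)$ of degree $N$. Let $\|\beta\|$ be its maximum modulus on $S\times S$, and let $g$ be the $(1,1)$ component of $G$.

Take in each cell the edge joining the first white and the first black vertex. By the determinantal formula, the conditional covariance of these edges in the cells $p$ and $q$ is, up to a negligible error,
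\[
\delta_{pq}\,\P(\text{edge }p\mid\cG)-(g+\beta)(p,q)\,(g+\beta)(q,p).
\]
This matrix is positive semidefinite. By the bounds on $G$ and Schur's test, the symmetric matrix $\Pi(p,q)=\beta(p,q)\beta(q,p)$ therefore satisfies
\[
\Pi\le C(1+r_1\|\beta\|)\,I .
\]

But $\Pi$ has nonnegative trace, and its rank is at most $(2N+1)^2$. So its negative eigenvalues are bounded as well, and $\|\Pi\|_{\rm HS}\le CN^2(1+r_1\|\beta\|)$.

On the other hand, the maximum of a product of two polynomials of degree $N$ on a box is at least $C^{-N}$ times the product of their maxima (Gelfond's inequality). The maximum and the root mean square over $S\times S$ are also comparable within $C^N$. As $|S|\asymp r_1^{3/2}$, we get
\[
r_1^{3/2}\|\beta\|^2\le C^N(1+r_1\|\beta\|),\qquad\text{so}\qquad\|\beta\|\le C^Nr_1^{-1/2}.
\]
This replaces $\log M$ by $O(\log(Mn)/\log n)$. After a bounded number of repetitions $N$ is bounded, and the claim follows if $\eps'$ is small enough.
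\end{proof}

\subsection{Linear observables}
A \emph{linear observable} at $u$ is a fixed affine combination of edge indicators near $u$, at time $k$ or a bounded number of steps later, with mean zero in the smooth phase. Its conditional mean given $\cG$ is a linear function of $B_\cG$; for later times this is shown below. Its \emph{symbol} is the value of this function at $e_\zeta\otimes e'_{\zeta'}$. The observable has \emph{order $q$} if its symbol vanishes to order $q$ at $\zeta=\zeta'=0$. In that case Proposition \ref{P:local} gives
\begin{equation}\label{E:order}
\E[O\mid\cG]\prec r^{-(1+q)/2}.
\end{equation}

Let $D_1,D_2$ be the forward differences in $X,Y$ on base sites, and $\Delta_1$ the second difference in $X$. Let $\varrho$ and $\sigma$ be the symbols of $D_2h$ and $D_1h$. Since $D_1D_2=D_2D_1$,
\begin{equation}\label{E:curl}
\sigma\cdot(e^{\zeta-\zeta'}-1)=\varrho\cdot(e^{E(\zeta)-E(\zeta')}-1).
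\end{equation}
Thus $D_1h$ has order $1$, and $\sigma(\zeta,\zeta)=\varrho(\zeta,\zeta)E'(\zeta)$. The increment $D_2h$ is a signed count of horizontal dimers. So $\varrho(0,0)$ is a nonzero multiple of $\partial\det K/\partial z_1$ at the critical point, which does not vanish because $m>0$.

Fix $\tau\in4\N$. Let $\cT h(X,Y)$ be the value at $Y+T\tau/4$ of the Lagrange interpolation of $h(X,\cdot)$ through the six nearest integers. The operator $\cT$ is bounded uniformly in $\tau$. Define
\[
\psi=h_{k+\tau}-\cT h_k,\qquad
\cE=\frac{nd}\tau D_2\psi+\frac{\ell^2}4\Delta_1h_k+\frac{d^4}{12}D_2^4h_k .
\]
So $\psi$ is the growth seen from the moving window, and $\cE$ is the linear KP operator applied to $h$. The ratios of $nd$, $\ell^2$ and $d^4$ do not depend on $n$.

\begin{lem}\label{L:symbol}
The observable $\psi$ has order $2$, and $\cE/(nd)$ has order $4$.
\end{lem}

\begin{proof}
\emph{Step 1: urban renewal.} Group the edges of the dimer graph into the four-cycles around the sites about to be updated. Every vertex lies on two of them. Let $P_\pm$ copy a function on vertices to these two cycles, with signs $+$ and $\pm$. Then $K=P_+^\top\mathsf kP_+$, where $\mathsf k$ has one $2\times2$ block for each cycle. The next Kasteleyn matrix is $K'=P_-^\top\mathsf k^{-1}P_-$.

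If $J$ is locally a two-sided inverse of $K$, then $\mathsf k-\mathsf kP_+JP_+^\top\mathsf k$ is annihilated by $P_+^\top$ on the left and by $P_+$ on the right. So
\[
P_-J'P_-^\top=\mathsf k-\mathsf kP_+JP_+^\top\mathsf k
\]
defines a matrix $J'$, which is locally a two-sided inverse of $K'$. Multiply out one block. If $J$ gives the edges of a cycle probabilities $p(e)$, then $J'$ gives them
\[
p'(e)=p(\text{opposite edge})+\pi(e)\Big(1-\sum_{\rm cycle}p\Big),
\]
where $\pi(e)$ is the probability of creating $e$ in an empty cycle. This is how shuffling acts on the edge probabilities of any law with the Gibbs property at that cycle \cite{Pro03}. The Gibbs property near $u$ persists for boundedly many steps.

After four steps the weights return to their values up to a common factor, and the characteristic polynomial is unchanged. So $K$ returns to itself up to a periodic gauge. Thus four steps act on $B_\cG$ by periodic finite-range operators on the left and right, which preserve null vectors. They multiply $e_\zeta\otimes e'_{\zeta'}$ by $f(\zeta)\tilde f(\zeta')$, with $f,\tilde f$ analytic.

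The symbol of $D_2(h_{k+4}-h_k)$ is $(f\tilde f-1)\varrho$, and it is divisible by $e^{\zeta-\zeta'}-1$. So $\tilde f=1/f$. The multiplier is therefore $e^{\Omega(\zeta)-\Omega(\zeta')}$, where $\Omega=\Omega_1\zeta+\Omega_2\zeta^2+\Omega_3\zeta^3+\cdots$ has real coefficients.

\emph{Step 2: the coefficients.} We read them off from (F1). Let $\bar h_k=\E h_k$, and use \eqref{E:order} with $r=\ell$. First,
\[
\bar h_{k+4}-\bar h_k=\Omega_1D_2\bar h_k+O_\prec(n^{-2/3}).
\]
Iterate this $\lfloor d\rfloor$ times against a smooth test function. The limit $\E\cN^t$ must then be invariant under vertical translation by $\Omega_1-T$, so $\Omega_1=T$. Taking $\tau=4$, we now have
\[
\bar h_{k+4}-\cT\bar h_k=(\Omega_2/E_2)D_1\bar h_k+O_\prec(n^{-1}).
\]
After $\lfloor\ell\rfloor$ iterations this gives $\Omega_2=0$, since $\E\cN^t$ is not invariant under any horizontal translation. So for every $\tau$, the observable $\psi$ has order $2$.

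Put $\lambda=-3n\Omega_3/(4d^3)$. By \eqref{E:curl}, up to terms of order $4$, the symbols of the three summands of $\cE$ are $\varrho d^4$ times
\[
-\lambda\,\frac{\zeta^3-\zeta'^3}3,\qquad\frac{(\zeta-\zeta')(\zeta+\zeta')^2}4,\qquad\frac{(\zeta-\zeta')^3}{12}.
\]
The last two add up to $(\zeta^3-\zeta'^3)/3$. Iterating over a macroscopic time, we find that $\E\cN^t$ solves
\begin{equation}\label{E:Airy-KP}
\big(\partial_t\partial_y+\lambda(\tfrac14\partial_x^2+\tfrac1{12}\partial_y^4)\big)\E\cN^t=0 .
\end{equation}
The double contour integral for the Airy kernel writes $\E\cN^t$ as a superposition of the functions $\exp(t(z^3-z'^3)/3+x(z^2-z'^2)-y(z-z'))$. By the same algebraic identity, it solves \eqref{E:Airy-KP} with $\lambda=1$. Since $\partial_t\partial_y\E\cN^t\not\equiv0$, we get $\lambda=1$.
\end{proof}

\subsection{Covariances in a strip}
Cut a window into vertical strips $I$, along columns of base sites $w$ cells apart. Let $R$ be conditional expectation given these columns and the outside of the window. Put $\omega=w/\ell$. Let $q(X)=X(w-X)/2$ for $0\le X\le w$, extended periodically so that it vanishes on the columns. Its mean is $\bar q=(w^2-1)/12$. A subscript $I$ restricts a sum to the strip. For smooth $f$ supported inside the window, set
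\[
\xi_I(f)=-\ip{fq}{\Delta_1h}_I,\qquad\xi(f)=\sum_I\xi_I(f).
\]
Summing by parts, $\xi_I(f)$ equals $Z_I(f+O(\omega))$ plus terms on the two bounding columns. In particular $\xi_I(f)\prec\omega$. The strips are conditionally independent, so
\begin{equation}\label{E:crude}
(1-R)Z(f)\prec\omega^{1/2},\qquad(1-R)\big(Z(f)-\xi(f)\big)\prec\omega^{3/2}.
\end{equation}

\begin{lem}\label{L:cov}
Let $n^{1/100}\le w\le rn^{-\eps}$ and $\omega_r=r/\ell$. Suppose that the rectangle defining $\cG$ contains the $r$-block around every site of $I$ in the supports of $f$ and $f'$. Then
\[
\E[\xi_I(f)\xi_I(f')\mid\cG]=\frac{\omega^2}6\,\E\big[Z_I((ff')_y)\mid\cG\big]
+O_\prec\big(\omega^6\omega_r^{-4}+\omega^4\omega_r^{-3/2}+\omega^2n^{-1/3}\big).
\]
This also holds without conditioning, with $r=\ell$. Consequently
\begin{equation}\label{E:var}
\sum_I\E\,\xi_I(f)^2\prec\omega^2+w/n,\qquad\|(1-R)Z(f)\|_2^2\prec\omega^2+w/n .
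\end{equation}
\end{lem}

\begin{proof}
The observable $\Delta_1h$ has order $3$. So the product of the two conditional means is $O_\prec(\omega^6\omega_r^{-4})$, and it remains to find the conditional covariance.

Write $j=D_1h$, so that $\xi_I(f)=\ip{D_1(fq)}j_I$. The covariance of $j(u)$ and $j(v)$ is a quadratic expression in $G+B$, where $B=B_\cG$. We treat separately the terms with no, two and one factors $B$.

\emph{No factor $B$.} These terms decay exponentially in $|u-v|$, and contribute $O(\omega^2n^{-1/3})$.

\emph{Two factors $B$.} Take one more horizontal difference in each of $u$ and $v$. We claim that the result is $O_\prec(r^{-4})$, which contributes $O_\prec(\omega^6\omega_r^{-4})$. If the vertical distance between $u$ and $v$ is at most $n^{-\eps'}\sqrt r$, this follows from Proposition \ref{P:local} and \eqref{E:curl}.

Otherwise, let $u$ and $v$ vary horizontally over a range $r'=rn^{-4\eps'}$. By Lemma \ref{L:apriori} and the decay of $G$, the terms involving $G$ are negligible there. By Lemma \ref{L:reg}, $\Cov(j(u),j(v)\mid\cG)$ is within $O(n^{-\infty})$ of a polynomial of degree $\log^Cn$ in the two horizontal coordinates. Its double partial sums are covariances of height differences, which are $O_\prec(1)$ by Lemma \ref{L:basic}(a). Markov's inequality for derivatives of polynomials bounds the required difference by $O_\prec(r'^{-4})$, and $\eps'$ is arbitrary.

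\emph{One factor $B$.} By the decay of $G$, only vertical distances $O_\prec(\sqrt w)$ matter, so Proposition \ref{P:local} applies. Insert \eqref{E:rep}. Expand $f'$ in vertical Fourier modes, which have frequency $O_\prec(1/d)$, and sum over $v$ in a column. This replaces $G$ by its vertical Fourier transform at a frequency $\theta''\prec r^{-1/2}$.

As a function of $\Delta X$, this transform decays exponentially on one side. On the other side it is a bounded multiple of $e_{\mathrm i\theta''}\otimes e'_{\mathrm i\theta''}$, and stays bounded. That part produces a factor $\sigma$ at $u$ and another at $v$, so it contributes $O_\prec(r^{-3/2})$. In the exponentially decaying part we set all frequencies to zero. The sum over the column, weighted by $f'$, is therefore
\[
f'\,S(\Delta X)\,\E[D_2h(u)\mid\cG]+O_\prec\big(r^{-3/2}+r^{-1}e^{-c'|\Delta X|}\big),
\]
where $S$ is a fixed, exponentially decaying sequence.

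To find $\sum S$, take $B=e_0\otimes e_0'$ and tilt the weights by $\exp(\theta\sum_vj(v))$. This replaces $z_2$ by $e^{\pm\theta}z_2$. The sum $\varrho(0,0)\sum S$ is the first-order change in the value of $j(u)$, when $e_0$ is varied by $-G\dot Ke_0$ and $e_0'$ by $-e_0'\dot KG$. These are periodic solutions of the linearized null vector equations. So they are gauge equivalent to the derivatives of $e_{\pm\theta}$ and $e'_{\pm\theta}$, up to multiples of $e_0$ and $e_0'$. Those multiples contribute $\sigma(0,0)=0$. Since $\sigma(\theta,\theta)=\varrho E'(\theta)$, we get $\sum S=\pm E''(0)=\pm2d^2/\ell$.

Finally $\sum_X(D_1q)^2=w\bar q$. Summing by parts in $Y$ gives the stated formula, up to the sign of the main term. That sign is $+$, because the unconditioned formula with $f=f'$ computes a second moment. Summing over $I$ and using \eqref{E:crude} gives \eqref{E:var}.
\end{proof}

\section{Proof of Proposition \ref{P:KP}}\label{S:KP}

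Fix a large window and a large $\tau\in4\N$. Divide $[k(s),k(t)]$ into \emph{batches} of $\tau$ steps; the last may have up to $2\tau$ steps and is treated in the same way. Fix $F$, and $V$ supported inside the window. We prove a discrete form of \eqref{E:KP} with error $C\tau^{-1/2}+o(1)$, where $C$ depends only on $F$ and $V$. Derivatives of $V$ are understood as rescaled lattice differences, and $Z_k=Z_k(V_y)$.

Up to rounding, we use the scales
\[
w=\ell\omega,\quad\omega=n^{-1/100},\qquad w'=\ell\omega^{3/5},\qquad r_j=n^{1/100+j\eta}\quad(0\le j\le J).
\]
Here $\eta$ is a small absolute constant, chosen so that $r_J=n^{2/3}$.

\subsection{The resampled density}
A \emph{grid} consists of the outside of the window, together with one of the following. To each grid we attach a threshold $\Theta$.
\begin{itemize}
\item A translate of the square grid of rows and columns with spacing $8r_0$. Here $\Theta=\tau/n$.
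\item A translate of the columns with spacing $r$, where $r$ is $w$, $w'$, or $8r_j$ with $r_j\le w$. Here $\Theta=n^\eta(r/n+r^2/\ell^2)$.
\end{itemize}
Let $R$ denote conditional expectation given a grid.

Start from $\rho_{k(s)}=\rho^n$. At the start of each batch, replace $\rho_k$ by $R\rho_k$ as long as some grid has $\|\rho_k-R\rho_k\|_2^2>\Theta$. Then set $\rho_{k+\tau}=\E[\rho_k(h_k)\mid h_{k+\tau}]$.

By Lemma \ref{L:censor} and \eqref{E:range}, every $\rho_k$ is increasing on the window. Each resampling can only increase the final expectation of a decreasing function. Resampling does not change $H$, so Lemma \ref{L:basic}(b) shows that a density supported on $\{H=b\}$ stays there, up to mass $o(1)$. If $\rho^n$ does not depend on $U$, no resampling ever occurs. These facts will give (ii).

Each resampling decreases $\|\rho_k\|_2^2$ by $\|\rho_k-R\rho_k\|_2^2>\Theta$, and shuffling does not increase it. So the norms $\|\rho_k-R\rho_k\|_2$, over all resamplings with a given spacing, add up to at most $\Theta^{-1/2}$. Their total effect on $\E[\rho_kF(Z_k)]$ is at most
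\[
C\,\Theta^{-1/2}\max\|Z_k-RZ_k\|_2 .
\]
For column grids this is $o(1)$ by \eqref{E:var}. For the square grid, $\|Z_k-RZ_k\|_2^2$ is a sum of local terms, one for each square. By (F2) it is within $o(1/n)$ of its value in the smooth phase, which is at most $C/n$ by (F3). So the total effect of all resamplings is $C\tau^{-1/2}+o(1)$.

We now study a single batch, and write $\rho=\rho_k$, $Z=Z_k$ and
\[
W=\rho F'(Z),\qquad W_2=\rho F''(Z).
\]
By construction and the bounds just used, for every grid
\begin{equation}\label{E:W}
\|W-RW\|_2+\|W_2-RW_2\|_2\le C\sqrt\Theta .
\end{equation}

\subsection{Decomposing the growth over scales}
Let $g_j(u)$ be the conditional mean of $\psi(u)$, given $h_k$ outside the $r_j$-block around $u$. Then
\[
\psi=\sum_{j=-1}^{J-1}\delta_j+g_J,\qquad\delta_{-1}=\psi-g_0,\quad\delta_j=g_j-g_{j+1}.
\]
By Lemma \ref{L:symbol} and \eqref{E:order}, $g_j\prec r_j^{-3/2}$. In particular $g_J\prec1/n$.

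The variable $\delta_j(u)$ depends only on the closed $r_{j+1}$-block around $u$ and on coins near $u$. It has mean zero given the outside of that block. So such variables with disjoint blocks are orthogonal. For any bounded weights $f$ on the support of $V$,
\begin{equation}\label{E:delta}
\|\ip f{\delta_j}\|_2^2\le n^{-2+C\eta}\,r_j^{-3/2}\sum_uf(u)^2\quad(j\ge0),\qquad
\|\ip f{\delta_{-1}}\|_2^2\le\frac Cn\|f\|_\infty^2 .
\end{equation}

The second bound holds for large $n$ with $C$ \emph{independent of $\tau$}. Indeed, only pairs of overlapping $r_0$-blocks contribute, so by (F2) we may work in the smooth phase. There $h_k$ and $h_{k+\tau}$ are both copies of $\gamma$, and (F3) gives $\|\ip f\psi\|_2^2\le C\|f\|_\infty^2/n$. The remaining part $\ip f{g_0}$ is smaller, by the first bound, which also holds in the smooth phase.

Since $\cT$ interpolates to order $d^{-6}$, we have $Z_{k+\tau}-Z_k=\ip{V_y}\psi+O_\prec(n^{-2})$. By \eqref{E:delta} its second moment is at most $C/n$. Hence
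\begin{equation}\label{E:Taylor}
\E\big[\rho\,(F(Z_{k+\tau})-F(Z_k))\big]=\E[W\ip{V_y}\psi]+O(1/n).
\end{equation}

From now on $R$, $I$, $q$ and $\xi$ refer to a column grid of spacing $w$. Let $\operatorname{av}$ denote the average over its $w$ translates, and let $\hat q=q/\bar q$, so that $\operatorname{av}\hat q=1$.

\begin{lem}\label{L:replace}
For bounded weights $f$ on the support of $V$,
\[
\big|\E[(W-RW)\ip{f\hat q}\psi]\big|\le\frac{C\sqrt\tau+o(1)}n,\qquad
\|R\ip{f\hat q}\psi_I\|_2\le n^{-1+C\eta}\omega^{-1/4}.
\]
\end{lem}

\begin{proof}
Call $\delta_j(u)$ \emph{interior} if its block meets no column of the grid. Such terms are annihilated by $R$. Let $\psi^*$ be the sum of the other terms and $g_J$.

For a term that is not interior, $u$ is within $r_{j+1}$ of a column, where $\hat q\le Cr_{j+1}/w$. So its weights in \eqref{E:delta} have sum of squares at most $Cn\min(1,r_{j+1}/w)^3$. Summing over $j$,
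\[
\|\ip{f\hat q}{\psi^*}\|_2^2\le n^{-1+C\eta}w^{-3/2}\asymp n^{-2+C\eta}\omega^{-3/2}.
\]
A single strip gains a factor $\omega$, which proves the second claim. By \eqref{E:W}, the pairing of $\ip{f\hat q}{\psi^*}$ with $W-RW$ is at most $n^{-1+C\eta}\omega^{1/4}=o(1/n)$.

It remains to pair the interior terms with $W$. Fix $j$. Split the sites into boundedly many groups, so that the blocks in each group avoid one grid of spacing $8r_{j+1}$. For $j=-1$ use square grids. Each group has conditional mean zero given its grid. So by \eqref{E:W} and \eqref{E:delta}, the pairing is at most $C\sqrt\tau/n$ for $j=-1$. For $j\ge0$ it is at most
\[
n^{-1+C\eta}\big(r_j^{-1/4}+(r_j/\ell)^{1/4}\big)=o(1/n),
\]
because interior terms have $r_j\le w$.
\end{proof}

\subsection{The sign of the nonlinear term}
Summing the definition of $\cE$ by parts in $Y$ gives
\begin{equation}\label{E:identity}
\frac n\tau\ip{V_y\hat q}\psi_I=-\frac{\ell^2}{4\bar q}\,\xi_I(V)+\frac1{12}Z_I(V_{yyyy}\hat q)-\ip{V\hat q}\cE_I .
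\end{equation}
Here $\ell^2/(4\bar q)=3\omega^{-2}(1+O(w^{-2}))$. We claim that
\begin{equation}\label{E:error}
\|R\ip{V\hat q}\cE_I\|_2\prec\omega^{-1}n^{-1/30}\le\omega^2 .
\end{equation}

At distance $r$ from the nearest column we have $\hat q\le Cr/w$. For $r\ge n^{1/15}$, Lemma \ref{L:symbol} gives $R\cE\prec nd\,r^{-5/2}$, and the sum over these sites is $O_\prec(\omega^{-1}n^{-1/30})$. For smaller $r$, use that a bounded-weight sum along a column of a single-time linear observable has $L^2$ norm $O(\sqrt d)$. This follows from \eqref{E:CJ} and the vertical decay of $G$. These sites contribute $O(\omega^{-1}n^{2/15}d^{-1/2})$, which proves \eqref{E:error}.

By \eqref{E:identity}, \eqref{E:error} and Lemma \ref{L:replace},
\begin{equation}\label{E:Rxi}
\|R\xi_I(V)\|_2\le n^{C\eta}\omega^{7/4}.
\end{equation}
The sign of $V$ has not been used yet, so this also holds for $V_y$.

By Lemma \ref{L:replace}, we may replace $\E[W\ip{V_y}\psi]$ in \eqref{E:Taylor} by $\operatorname{av}\E[(RW)\ip{V_y\hat q}\psi]$. Insert \eqref{E:identity}, and use
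\[
\E[(RW)\xi]=\E[W\xi]-\E[W(1-R)\xi],\qquad\operatorname{av}\xi(V)=-\bar q\ell^{-2}Z_k(V_{xx}).
\]
Put $\hat Z_1=(1-R)Z$ and $\hat Z_0=(1-R)Z_k(V)$. With \eqref{E:crude}, \eqref{E:W} and \eqref{E:error}, we obtain
\begin{equation}\label{E:drift}
\frac n\tau\E[W\ip{V_y}\psi]=\E\big[WZ_k\big(\tfrac14V_{xx}+\tfrac1{12}V_{yyyy}\big)\big]
+\frac3{\omega^2}\operatorname{av}\E[W\hat Z_0]+O(\tau^{-1/2})+o(1).
\end{equation}

Expand $F'$ between $RZ$ and $Z$. By \eqref{E:crude} and \eqref{E:var},
\[
\E[W\hat Z_0]=\E\big[F'(RZ)\Cov(\rho,Z_k(V)\mid\text{grid})\big]+\E[W_2\hat Z_1\hat Z_0]+O_\prec(\omega^{5/2}).
\]
The first term is nonnegative by the FKG inequality, because $F'\ge0$, $V\ge0$ and $\rho$ is increasing on the window. This is the only place where we discard a term.

\subsection{The second-order term}
Let $\Xi=\sum_I\xi_I(V_y)\xi_I(V)$. Both $\hat Z_1\hat Z_0$ and $\sum_I|\xi_I(V_y)\xi_I(V)|$ are $O_\prec(\omega)$, and have $L^1$ norm $O_\prec(\omega^2)$. So their $L^2$ norms are $O_\prec(\omega^{3/2})$.

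By \eqref{E:W}, in a pairing with either $\hat Z_1\hat Z_0$ or $\Xi$, we may exchange $W_2$ and $RW_2$ at a cost $n^{C\eta}\omega^{5/2}$. By conditional independence of the strips, \eqref{E:crude} and \eqref{E:Rxi},
\[
\|R(\hat Z_1\hat Z_0)-R\,\Xi\|_1\le n^{C\eta}\omega^{5/2}.
\]
Hence $\E[W_2\hat Z_1\hat Z_0]=\E[W_2\Xi]+o(\omega^2)$.

Split the strips into boundedly many groups, each at distance at least $w'/4$ from one grid of spacing $w'$. For each group, replace $W_2$ by its conditional expectation given that grid. This costs $n^{C\eta}\omega^{3/5+3/2}=o(\omega^2)$.

Now apply Lemma \ref{L:cov} with $\omega_r\asymp\omega^{3/5}$. The error is $O_\prec(\omega^{3.1})$ for each strip, and there are $O(1/\omega)$ strips. Undoing the conditional expectation, we find
\[
\frac3{\omega^2}\E[W_2\hat Z_1\hat Z_0]=\frac12\E\big[W_2Z_k((VV_y)_y)\big]+o(1).
\]

\subsection{Passing to the limit}
Combine this with \eqref{E:Taylor} and \eqref{E:drift}. Sum over the $O(n/\tau)$ batches, and add the effect of resampling. This gives the discrete form of \eqref{E:KP} between any two batch times, with a uniform error $C\tau^{-1/2}+o(1)$. Let $\tau$ and the window grow slowly with $n$. Then the error tends to zero for a countable dense family of pairs $(F,V)$.

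For each such pair, $\E[\rho_kF(Z_k)]+Ck/n$ is nondecreasing up to $o(1)$. By Helly's theorem, along a subsequence it converges at every macroscopic time $r\in[s,t]$. Since $0\le\rho_k\le1$, Lemma \ref{L:basic}(a) shows that every limit of the weighted law of the counts has a $[0,1]$-valued density with respect to the law of $\cP^r$. The limits just found determine this density, and we call it $\rho_r$.

At time $s$ we use the density before any resampling, which gives (i). Part (ii) follows from the properties of the resampled density noted above. The right side of the discrete inequality converges by Lemma \ref{L:basic}(a) and bounded convergence. This proves (iii) for the countable family, and the general case follows by approximation. \qed

\end{document}
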